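\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\eps{\varepsilon}

\title{The cover time of random trees and the Brownian snake}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We write the local times of a random walk on a tree as a functional of the Brownian motion indexed by that tree. It follows that, for trees and for graphs with few cycles, rescaled cover times converge when the walks converge and this Gaussian field is equicontinuous. Stable Galton--Watson trees and the critical Erd\H os--R\'enyi graph are examples. For the uniform tree on $n$ vertices, the mean cover-and-return time is asymptotic to $4\sqrt{2\pi}\,n^{3/2}$, whereas Aldous conjectured $6\sqrt{2\pi}\,n^{3/2}$.

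\medskip
\textit{A.M.S. Classification.} 60J55 (primary), 05C81, 60J80 (secondary).
\end{abstract}

\section{Introduction}

The cover time $C(G)$ of a finite connected rooted graph $G$ is the number of steps that simple random walk, started at the root, needs to visit every vertex. The cover-and-return time $C^+(G)$ also counts the way back to the root. Ding, Lee \& Peres \cite{DLP} determined the order of the mean cover time from the Gaussian free field. Ding \cite{Ding} and Zhai \cite{Zhai} obtained the leading constant when $C(G)$ is concentrated.

On critical random structures the cover time is not concentrated, and one looks for a limit law. For the uniform tree $T_n$ on $n$ labelled vertices, Aldous \cite{Aldous91} conjectured in 1991 that
\begin{equation}\label{conj}
\E C^+(T_n)\sim 6\sqrt{2\pi}\,n^{3/2}.
\end{equation}
For the largest component of the critical Erd\H os--R\'enyi graph, Barlow, Ding, Nachmias \& Peres \cite{BDNP} showed that the cover time has order $n$.

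In many such models the rescaled walk converges \cite{ALW,Croydon12,Croydon18}, and so do its local times \cite{Noda}. This does not give the cover time. As Croydon \cite{Croydon15} pointed out, it leaves a gap between the time when the limit process has been everywhere and the time when its local time is positive everywhere. Andriopoulos, Croydon, Margarint \& M\'enard \cite{ACMM} closed the gap for the Brownian continuum random tree (CRT), using its recursive self-similarity. They obtained a limit law for Galton--Watson trees with finite variance, and confirmed \eqref{conj} up to the value of the constant. As far as we know, the constant, the stable trees and the critical random graph have remained open.

Our starting point is the way Janson \& Chassaing \cite{JC} treat the center of mass of the integrated superBrownian excursion (ISE). They freeze the tree, so that the head of the Brownian snake becomes a Gaussian field, and only afterwards average over the tree, by means of a quadratic recursion. The time spent by a walk is likewise an integral over the tree, that of its local times. For a frozen tree, the square root of the local time is the same Gaussian field plus a monotone drift.

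In this paper, we use this representation to prove a limit theorem for cover times that needs no self-similarity (Theorem \ref{limit}). We apply it to stable trees and to the critical random graph (Theorem \ref{examples}). We then show that \eqref{conj} is false as stated, and true with $4$ in place of $6$ (Theorem \ref{mean}).

\section{Local times and the Brownian snake}

Let $G$ have root $o$, graph distance $d$ and $m(G)$ edges. We run the walk in continuous time, with a jump along each edge at rate 1, and let $L_x(t)$ be the time spent at $x$ up to time $t$. The process $\sum_x\deg(x)L_x(t)$ is the compensator of the number of steps. Hence the mean number of steps between stopping times $\tau'\le\tau$ is
\begin{equation}\label{steps}
\sum_x\deg(x)\,\E\bigl[L_x(\tau)-L_x(\tau')\bigr].
\end{equation}
Let $M(G)$ be the value of $L_o$ when the last vertex is reached. Excursions from $o$ start at rate $\deg(o)$ and have $2m(G)/\deg(o)$ steps on average, so Wald's identity gives
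\begin{equation}\label{wald}
\E C^+(G)=2m(G)\,\E M(G).
\end{equation}

A finite rooted tree $T$ is also seen as a metric space, each edge being a unit segment. Let $\eta$ be Brownian motion indexed by this space: the centered Gaussian field with $\eta_o=0$ and $\E(\eta_x-\eta_y)^2=d(x,y)$. On the CRT, the analogue of $\eta$ is the head of the Brownian snake, whose occupation measure is the ISE.

For a subtree $S\ni o$, let $\pi_S(x)$ be the point of $S$ nearest to $x$. The \emph{bush} of a vertex $x\in S$ is $\pi_S^{-1}(x)$. Put
\[
\Gamma(T)=\E\max_x|\eta_x|,\qquad
\gamma(T,S)=\E\max_x|\eta_x-\eta_{\pi_S(x)}|.
\]
These expectations are over $\eta$ only. Since $\E|\eta_x-\eta_y|=\sqrt{2d(x,y)/\pi}$,
\begin{equation}\label{heights}
\text{$T$ has height at most $\tfrac\pi2\Gamma(T)^2$, and each bush at most $\tfrac\pi2\gamma(T,S)^2$.}
\end{equation}
If $S\subset S'$, the maximum that defines $\gamma(T,S')$ is at most twice the one that defines $\gamma(T,S)$.

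The \emph{core} of a rooted graph $G$ is the smallest connected subgraph that contains $o$ and all cycles. For a tree it is $\{o\}$. The graph consists of its core with trees attached. For $v$ outside the core, let $h(v)$ be the height of the tree formed by $v$ and its descendants. The \emph{trimmed graph} $G^{(r)}$ consists of the core and the vertices with $h(v)\ge r$. It has bushes as above, and $\gamma(G,r)$ denotes the mean maximum of the absolute value of a Brownian motion indexed by these bushes and started from 0 at their roots. For a tree, $\gamma(T,r)=\gamma(T,T^{(r)})$.

\section{The basic identity}

Let $T$ be a finite tree and fix a vertex $z$. The walk starts at $o$, and for $a>0$ we let $\theta_a$ be the first time at which $L_z=a^2/2$.

Let $\chi=1$ on the segment $[z,o]$ and $\chi=-1$ elsewhere. Define $\phi^a$ by solving
\begin{equation}\label{sde}
\phi^a_x=a+\eta_x-\eta_z+\int_{[z,x]}\frac{\chi(y)}{2\phi^a_y}\,dy
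\end{equation}
along each geodesic from $z$, with absorption at 0. Thus $\phi^a$ is a Bessel process of dimension 2 on $[z,o]$, where it stays positive, and of dimension 0 elsewhere. The same $\eta$ is used for all $a$. Put
\[
J_a=\int_{[z,o]}\frac{dy}{2(\phi^a_y)^2}.
\]

\begin{thm}\label{basic}
For every $a>0$, as fields indexed by the vertices of $T$,
\[
\bigl(\sqrt{2L_x(\theta_a)}\bigr)_x\overset{law}=(\phi^a_x)_x.
\]
Moreover, the following hold almost surely.
\begin{itemize}
\item[a)] If $\phi^a_x>0$ and $\eps>0$, then $\phi^{a+\eps}_x\ge\phi^a_x+\eps e^{-J_a}$.
\item[b)] Let $B$ be a subtree whose point nearest to $z$ is $x$, and let $h$ be its height measured from $x$. If
\[
\phi^a_x>\max_{y\in B}(\eta_x-\eta_y)+\sqrt{2h},
\]
then $\phi^a>0$ on $B$.
\item[c)] If $z=o$ and $\phi_x^a>0$, then $\phi^a\le a+\eta$ on $[o,x]$.
\end{itemize}
\end{thm}

\begin{proof}
Construct the walk from independent Poisson clocks of rate 1, one for each oriented edge $(x,y)$, run by the local time $L_x$. Let $y$ be a neighbour of $x$, farther from $z$. At time $\theta_a$ the walk is at $z$. So the number of jumps from $y$ to $x$ equals the number of jumps from $x$ to $y$, plus one if $y\in[z,o]$. Also, $L_y(\theta_a)$ is the time shown by the clock $(y,x)$ at the last of these jumps, or 0 if there is none.

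Different edges use different clocks. The local times therefore form a Markov chain indexed by $T$ oriented away from $z$. Given $L_x=\ell$, the variable $L_y$ is a sum of Poisson$(\ell)$ standard exponential variables, with one more if $y\in[z,o]$. Its Laplace transform is
\[
(1+s)^{-\delta/2}\exp\bigl(-\ell s/(1+s)\bigr),\qquad \delta=2\cdot\mathbf 1_{y\in[z,o]}.
\]
This says that $2L$ evolves as a squared Bessel process of dimension $\delta$ during one unit of time, and proves the identity.

For a), let $D=\phi^{a+\eps}-\phi^a$. The Gaussian term cancels in \eqref{sde}. Along a geodesic from $z$, while both fields are positive,
\[
D'=-\frac{\chi\,D}{2\phi^a\phi^{a+\eps}}.
\]
Hence $D>0$, and $\phi^{a+\eps}$ is positive as long as $\phi^a$ is. We get $D'\ge-D/(2(\phi^a)^2)$ on $[z,o]$ and $D'\ge0$ elsewhere, which gives a).

For b), put $b=\sqrt{h/2}$. Along a geodesic from $x$ in $B$, and until $\phi^a$ reaches $b$, the integral in \eqref{sde} decreases by at most $h/(2b)=b$. The assumption, with $\sqrt{2h}=2b$, then keeps $\phi^a$ strictly above $b$.

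Finally, c) holds because $\chi=-1$ almost everywhere when $z=o$.
\end{proof}

\begin{rem}
The identity in law is the Ray--Knight theorem on a tree. It is a standard tool for cover times, see \cite{ACMM,BRZ}, and the domination c) is due to Ding \cite{Ding}. What we add is the use of a). A vertex that is barely visited at level $a$ has a definite amount of local time at level $a+\eps$, and this holds for all vertices at once.
\end{rem}

Let $S\ni o$ be a subtree, and let a partition of its vertices into \emph{blocks} be given. Let $\tau'$ be the first time at which every block contains a visited vertex. Let $\tau$ be the first time at which every block contains a vertex whose whole bush has been visited. If the blocks are singletons, $\tau'$ and $\tau$ are the cover times of $S$ and $T$. Larger blocks will serve for graphs with cycles.

\begin{lem}\label{trim}
For $a,\eps>0$ and $j\ge0$,
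\[
\P(\tau>\theta_{a+\eps})\le\P(\tau'>\theta_a)+\P(J_a>j)+4e^j\gamma(T,S)/\eps.
\]
\end{lem}

\begin{proof}
The first two events depend only on the set of visited vertices, so we may read them on $\phi^{a+\eps}$ and $\phi^a$. Put $Y=\max_x|\eta_x-\eta_{\pi_S(x)}|$ and $\gamma=\E Y$. Suppose that every block contains a vertex where $\phi^a>0$, that $J_a\le j$, and that
\begin{equation}\label{small}
2Y+\sqrt\pi\,\gamma<\eps e^{-j}.
\end{equation}
By a), $\phi^{a+\eps}\ge\eps e^{-j}$ at these vertices and on $[z,o]$.

Let $S'=S\cup[z,o]$. On a bush of $S'$, the field $\eta$ differs from its value at the root of the bush by at most $2Y$. By \eqref{heights}, the height $h$ of such a bush satisfies $\sqrt{2h}\le\sqrt\pi\gamma$. So b) shows that $\phi^{a+\eps}>0$ on the $S'$-bushes of the chosen vertices and of the vertices of $[z,o]$. Together with $[z,o]$, these cover the $S$-bushes of the chosen vertices.

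By Markov's inequality, \eqref{small} fails with probability at most $(2+\sqrt\pi)\gamma e^j/\eps$.
\end{proof}

\section{The scaling limit}

We first turn Lemma \ref{trim} into an estimate on the number of steps, by letting $z$ vary.

\begin{prop}\label{time}
There is a finite nondecreasing function $\omega$, with $\omega(0+)=0$, such that the following holds. For all $T$, $S$ and blocks as above, and every $\Gamma\ge\Gamma(T)$, the mean number of steps between $\tau'$ and $\tau$ is at most
\[
m(T)\,\Gamma^2\,\omega\bigl(\gamma(T,S)/\Gamma\bigr).
\]
\end{prop}

\begin{proof}
Fix $z$, and put $f(a)=\P(\tau>\theta_a)$ and $f_0(a)=\P(\tau'>\theta_a)$. Then $f_0\le f$ and
\[
\E\bigl[L_z(\tau)-L_z(\tau')\bigr]=\int_0^\infty\bigl(f(a)-f_0(a)\bigr)\,a\,da.
\]
Apply b) with $B=T$. By \eqref{heights} and the equivalence of moments of Gaussian maxima,
\[
f(a)\le\P\bigl(2\max|\eta|+\sqrt{2\pi}\,\Gamma\ge a\bigr)\le c\,(\Gamma/a)^4,
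\]
with $c$ universal. The integral over $a\ge A\Gamma$ is thus at most $c\Gamma^2/A^2$.

By a), $J_a$ decreases with $a$, and $d(z,o)\le2\Gamma^2$. By Brownian scaling, $J_a$ is therefore stochastically smaller, for $a\ge\eps\Gamma$, than
\[
J^\eps=\int_0^2\frac{dt}{2\beta_t^2},
\]
where $\beta$ is a Bessel process of dimension 2 started at $\eps$. This variable is a.s.\ finite, and its law depends only on $\eps$. Lemma \ref{trim}, with $\eps\Gamma$ in place of $\eps$, gives
\begin{align*}
\int_0^{A\Gamma}f(a)\,da&\le2\eps\Gamma+\int_{\eps\Gamma}^{A\Gamma}f(a+\eps\Gamma)\,da\\
&\le2\eps\Gamma+\int_0^{A\Gamma}f_0(a)\,da
+A\Gamma\Bigl(\P(J^\eps>j)+\frac{4e^j\gamma(T,S)}{\eps\Gamma}\Bigr)
\end{align*}
for $0<\eps<A$. Consequently
\[
\frac{\E[L_z(\tau)-L_z(\tau')]}{\Gamma^2}
\le\frac c{A^2}+2A\eps+A^2\P(J^\eps>j)+\frac{4A^2e^j}\eps\,\frac{\gamma(T,S)}\Gamma .
\]
The first three terms are made small by choosing $A$, then $\eps$, then $j$. The bound is uniform in $z$, and \eqref{steps} finishes the proof.
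\end{proof}

Now let $G_n$ be random finite connected rooted graphs, and $X^n$ simple random walk on $G_n$, in discrete time. The \emph{surplus} of $G_n$ is its number of independent cycles. The girth of a tree is infinite.

\begin{thm}\label{limit}
Let $r_n,t_n\to\infty$, and assume the following.
\begin{itemize}
\item[(i)] On some probability space, the spaces $(G_n,d/r_n)$ and a random compact space $K$ are isometrically embedded in a common metric space. Almost surely, $G_n\to K$ in the Hausdorff distance, and $X^n_{\lfloor t_nt\rfloor}\to X_t$ locally uniformly in $t$, where $X$ is a continuous path in $K$.
\item[(ii)] The surplus of $G_n$, the ratio $r_n/\mathrm{girth}(G_n)$ and the ratio $m(G_n)r_n/t_n$ are tight.
\item[(iii)] For every $\eps>0$,
\[
\lim_{\rho\to0}\limsup_{n\to\infty}\P\bigl(\gamma(G_n,\rho r_n)>\eps\sqrt{r_n}\bigr)=0.
\]
\end{itemize}
Then $C(G_n)/t_n$ converges in probability to
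\[
C(X)=\inf\{t:X([0,t])=K\}\in[0,\infty].
\]
\end{thm}

\begin{proof}
If $C(G_n)\le t\,t_n$ along a subsequence, then the compact set $X([0,t])$ is dense in $K$. Hence $\liminf C(G_n)/t_n\ge C(X)$ a.s. It remains to show that, for fixed $t$ and $\eps>0$,
\begin{equation}\label{goal}
\P\bigl(C(X)<t,\ C(G_n)>(t+2\eps)t_n\bigr)\to0.
\end{equation}
We may discard events of arbitrarily small probability. So we assume that the three quantities in (ii), and $\operatorname{diam}(G_n)/r_n$, are at most a constant $k$. A small number $\rho$ will be chosen last.

\smallskip
\emph{Covering the trimmed graph.}
On $\{C(X)<t\}$, for large $n$, every vertex is within $\rho r_n$ of a vertex visited by time $t\,t_n$. A vertex $v$ with $h(v)\ge2\rho r_n$ then has a visited descendant, and so has been visited.

The core is a union of at most $3k$ paths, possibly closed, whose inner vertices have degree 2 in the core and differ from $o$. The unvisited vertices of such a path $P$ always form an interval. At time $t\,t_n$ this interval has at most $2\rho r_n$ vertices, since its middle is within $\rho r_n$ of the range.

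Let $\kappa_P$ be the first time at which the walker and the unvisited vertices of $P$ lie in a connected subgraph with at most $3\rho r_n$ edges. Then $\kappa_P\le t\,t_n$. Indeed, if $P$ has been visited by time $t\,t_n$, look at the last moment before then when a new vertex of $P$ was reached. If it has not, look at a moment when the walker was within $\rho r_n$ of $P$.

The commute time across an edge is at most $2m(G_n)$. So the walk covers $P$ within $6m(G_n)\rho r_n$ further steps on average after $\kappa_P$. Thus, on $\{C(X)<t\}$, the graph $G_n^{(2\rho r_n)}$ is covered by time $(t+\eps)t_n$, except with probability $18k^2\rho/\eps+o(1)$.

\smallskip
\emph{Lifting to a tree.}
Lift $X^n$ to the universal cover of $G_n$. Balls of radius $r_n/(3k)$ in $G_n$ are trees, and the rescaled walks are asymptotically equicontinuous by (i). So there is a constant $D>k$ such that, except with small probability, the lift stays at distance less than $Dr_n-1$ from its starting point up to time $(t+2\eps)t_n$.

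Let $T$ consist of the lifted core vertices within $Dr_n$ of the starting point, together with their attached trees. When $G_n$ is a tree, $T=G_n$. Couple the lift with the walk on $T$ until it reaches distance $Dr_n-1$.

A non-backtracking path in the core has a choice at a bounded number of vertices, whose core degrees are bounded. It needs at least $r_n/k$ steps to return to a vertex. So the number of maximal such paths from $o$ of length at most $Dr_n$ is bounded in terms of $k$ and $D$. In particular, each vertex of $G_n$ has between 1 and $k_1=k_1(k,D)$ lifts in $T$.

By (iii) we may assume that $\gamma(G_n,\rho_0r_n)\le\sqrt{r_n}$ for some fixed $\rho_0$. Distinct leaves of $G_n^{(\rho_0r_n)}$ outside the core have descendants at mutual distances at least $2\rho_0r_n$. By (i) we may assume that there are boundedly many of them. The lift of $G_n^{(\rho_0r_n)}$ in $T$ is then a union of boundedly many paths of length $O(r_n)$ starting at the root. Hence $\Gamma(T)\le k_2\sqrt{r_n}$, with $k_2$ independent of $n$ and $\rho$.

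\smallskip
\emph{Covering the bushes.}
Let $S$ be the lift of $G_n^{(2\rho r_n)}$ in $T$, and let a block consist of all lifts of one vertex. While the coupling lasts, $\tau'$ is the cover time of $G_n^{(2\rho r_n)}$, and $G_n$ is covered at time $\tau$. Moreover,
\[
m(T)\le k_1m(G_n),\qquad\gamma(T,S)\le k_1\gamma(G_n,2\rho r_n).
\]
By Proposition \ref{time}, given $G_n$, the probability of more than $\eps t_n$ steps between $\tau'$ and $\tau$ is at most
\[
\frac{k\,k_1k_2^2}{\eps}\;\omega\Bigl(\frac{k_1\gamma(G_n,2\rho r_n)}{k_2\sqrt{r_n}}\Bigr).
\]
Letting $n\to\infty$ and then $\rho\to0$, we obtain \eqref{goal} from (iii).
\end{proof}

\begin{rem}
Condition (iii) cannot be omitted. Attach to the root of the uniform tree $\lfloor n^{1/4}\rfloor$ paths of length $\lfloor b\sqrt n/\log n\rfloor$. They affect neither the limit space nor the limit process. The local times at the root needed to cover them are independent exponential variables, whose maximum is asymptotic to $b\sqrt n/4$. Here $b$ is arbitrarily large.
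\end{rem}

\section{Random trees and random graphs}

Condition (iii) is checked by chaining. For a finite tree $T$ and $j\ge0$, let $N_j$ be the number of vertices $v\ne o$ with $h(v)=\lfloor2^{j-1}\rfloor$. The subtrees rooted at these vertices are disjoint.

\begin{lem}\label{chain}
For $p\ge1$, $i\ge0$ and $S=T^{(2^i)}$,
\[
\Bigl\|\max_x|\eta_x-\eta_{\pi_S(x)}|\Bigr\|_p\le c_p\sum_{j=0}^i\bigl(2^j\log(1+N_j)\bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
The part of $T^{(\lfloor2^{j-1}\rfloor)}$ outside $T^{(2^j)}$ is covered by $N_j$ paths of length at most $2^j$, each starting on $T^{(2^j)}$. The maximum of $N_j$ Brownian maxima over time $2^j$, independent or not, has $L^p$ norm at most $c_p(2^j\log(1+N_j))^{1/2}$. Now sum over $j$.
\end{proof}

From now on $T_n$ is a critical Galton--Watson tree conditioned to have $n$ vertices, where $n$ runs through the possible sizes. The Poisson offspring law gives the uniform rooted labelled tree.

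\begin{lem}\label{gw}
If the offspring variance is finite and positive, then (iii) holds with $r_n=\sqrt n$, and $\E\max|\eta|^4=O(n)$. Here the expectation is over both $T_n$ and $\eta$.
\end{lem}

\begin{proof}
Let $T$ be the unconditioned tree. For a given tree $\mathsf t$ with at most $n/2$ vertices, the mean number of fringe subtrees of $T_n$ equal to $\mathsf t$ is $O(n\P(T=\mathsf t))$, uniformly in $\mathsf t$ \cite[Section 5]{Janson}. The height of $T$ equals $r$ with probability $O((1+r)^{-2})$. At most one of the subtrees counted by $N_j$ has more than $n/2$ vertices. Therefore
\[
\E N_j\le1+O(n4^{-j}).
\]
The height of $T_n$ exceeds $r$ with probability $O(e^{-cr^2/n})$ for some $c>0$ \cite{ADJ}, and this bounds $\P(N_j>0)$.

Consider the $L^4$ norm of $(2^j\log(1+N_j))^{1/2}$. For $2^j\le\sqrt n$, Jensen's inequality shows that it is
\[
O\bigl(2^{j/2}\log^{1/2}(2+n4^{-j})\bigr).
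\]
For $2^j>\sqrt n$, the Cauchy--Schwarz inequality shows that it is $O(2^{j/2}e^{-c'4^j/n})$ with $c'>0$. The sum over all $j$ is $O(n^{1/4})$. The sum over $2^j\le2\rho\sqrt n$ is $O(n^{1/4}\sqrt{\rho\log(1/\rho)})$ for small $\rho$. Both claims follow from Lemma \ref{chain}.
\end{proof}

\begin{thm}\label{examples}
\begin{itemize}
\item[(1)] Let the offspring law be in the domain of attraction of a stable law of index $\alpha\in(1,2]$. Choose $r_n$ so that $T_n/r_n$ converges to the $\alpha$-stable tree. Then $C(T_n)/(2nr_n)$ converges in distribution to the cover time of Brownian motion on that tree.
\item[(2)] Let $\lambda\in\mathbb R$, and let $G_n$ be the largest component of $G(n,n^{-1}+\lambda n^{-4/3})$, rooted at its smallest vertex. Then $C(G_n)/n$ converges in distribution to the cover time of the diffusion of \cite{Croydon12} on the continuum random graph of \cite{ABG}.
\end{itemize}
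Both limits are a.s.\ finite.
\end{thm}

The case of finite variance in (1) is the result of \cite{ACMM}.

\begin{proof}
(1) The contour functions of $T_n$, divided by $r_n=n^{1-1/\alpha+o(1)}$, converge uniformly in distribution \cite{Duquesne}. Hence the trees, with their normalized degree measures, converge in the pointed Gromov--Hausdorff--Prokhorov sense, and the limit measure has full support. Such convergence implies that of the walks, in a common embedding and on the time scale $t_n=2nr_n$ \cite{ALW,Croydon18}. Skorokhod's representation gives (i), and (ii) is trivial.

Marzouk \cite{Marzouk} proved that the $b$-H\"older norms of the rescaled height functions are tight for every $b<1-1/\alpha$. The subtrees counted by $N_j$, $j\ge1$, occupy disjoint intervals on which the height function oscillates by $2^{j-1}$. Also $N_0\le n$. So, with probability close to 1 for a large constant $A$,
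\[
N_j\le(Ar_n2^{-j})^{A}\qquad\text{whenever }2^j\le r_n.
\]
Lemma \ref{chain} now gives (iii). It also shows that $\Gamma(T_n)/\sqrt{r_n}$ is tight, since the rescaled height is tight. Proposition \ref{time} with $S=\{o\}$ then shows that the limit is finite.

(2) Take $r_n=n^{1/3}$ and $t_n=n$. Condition (i) follows from the convergence of $G_n$ and of its walk proved in \cite{Croydon12}. The size $q$ of $G_n$ has order $n^{2/3}$, its surplus $s$ is tight, and its cycles have lengths of order $n^{1/3}$, all in probability \cite{ABG,LPW}. This gives (ii).

Let $T$ be the depth-first spanning tree of $G_n$. Given $q$ and $s$, its density with respect to the uniform tree is proportional to $\binom{a(T)}s$, where $a(T)$ is the area under the depth-first walk \cite{ABG}. Under the uniform law, $a(T)/q^{3/2}$ converges with all moments to a positive variable. So, for bounded $s$, these densities are bounded in $L^2$ as $q\to\infty$, and (iii) passes from Lemma \ref{gw} to $T$.

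Each bush of $G_n^{(r)}$ is contained in a bush of $T^{(r)}$. Thus $\gamma(G_n,r)\le2\gamma(T,r)$, and (iii) holds for $G_n$. The limit is finite by \cite{BDNP}.
\end{proof}

\section{The first moment}

\begin{thm}\label{mean}
If the offspring variance $\sigma^2$ is finite and positive, then
\[
\E C^+(T_n)\sim\frac{4\sqrt{2\pi}}{\sigma}\,n^{3/2}.
\]
In particular, for the uniform tree on $n$ labelled vertices the constant is $4\sqrt{2\pi}$.
\end{thm}

\begin{proof}
By \eqref{wald}, it is enough to show that $\sigma\E M(T_n)/\sqrt n\to2\sqrt{2\pi}$. We first show that there is a universal limit.

\begin{prop}\label{Mlimit}
There is a random variable $M>0$, whose law does not depend on the offspring law, such that $\sigma M(T_n)/\sqrt n\to M$ in distribution. Moreover, $\E M(T_n)^2=O(n)$.
\end{prop}

\begin{proof}
Take $z=o$, and let $H_n$ be the height of $T_n$. Parts b) and c) of Theorem \ref{basic} give the stochastic inequalities
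\begin{equation}\label{sandwich}
\max(-\eta)\ \le_{st}\ \sqrt{2M(T_n)}\ \le_{st}\ \max(-\eta)+\sqrt{2H_n}.
\end{equation}
The moment bound follows from \eqref{heights} and Lemma \ref{gw}.

Put $r_n=\sqrt n/\sigma$. By Aldous' theorem \cite{Aldous93}, we may assume that $T_n/r_n$ converges a.s.\ to the CRT coded by twice the normalized Brownian excursion. For a finite set $A$ of non-root points in a metric tree, define
\[
F_A(\ell)=\sum_{B\subset A}(-1)^{|B|}\exp\bigl(-\ell/\mathcal R(o,B)\bigr).
\]
Here $\mathcal R(o,B)$ is the effective resistance between $o$ and $B$, and $\mathcal R(o,\emptyset)=\infty$. In a finite tree, excursions from $o$ that hit $B$ occur at rate $1/\mathcal R(o,B)$. So $F_A(\ell)$ is the probability that all of $A$ is visited before $L_o$ exceeds $\ell$. By the series and parallel laws, it depends continuously on the distances between the points of $A\cup\{o\}$.

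Let $A_k$ consist of $k$ independent uniform points of the CRT, with $A_k\subset A_{k+1}$. Let $A_{k,n}\subset T_n$ approximate $A_k$. Then $F_{A_{k,n}}(\ell r_n)\to F_{A_k}(\ell)$. These limits decrease with $k$, to $F(\ell)$ say, and clearly
\[
\limsup_n\P\bigl(M(T_n)\le\ell r_n\bigr)\le\E F(\ell).
\]

Conversely, fix $\rho>0$. With probability tending to 1 as $n\to\infty$ and then $k\to\infty$, the subtree $S$ spanned by $o$ and $A_{k,n}$ contains $T_n^{(\rho r_n)}$. In that case $\gamma(T_n,S)\le2\gamma(T_n,\rho r_n)$. Apply Lemma \ref{trim} with $z=o$ and $j=0$, and use (iii) to let $\rho\to0$. For all $a,\eps>0$ we obtain
\[
\liminf_n\P\bigl(M(T_n)\le\tfrac12(a+\eps)^2r_n\bigr)\ge\E F(a^2/2).
\]
The two bounds, with tightness, prove convergence to a law determined by $\E F$. This law has no mass at 0, since $F\le F_{A_1}$ and $F_{A_1}(0+)=0$.
\end{proof}

It remains to compute $\E M$, and we may use the Poisson offspring law. As in the heuristic argument of \cite{Aldous91}, we pass to the unconditioned tree $T$. Put
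\[
u(x)=\P(M(T)>x),\qquad x>0.
\]
We have $\P(|T|=n)\sim(2\pi)^{-1/2}n^{-3/2}$, and Proposition \ref{Mlimit} gives $\P(M(T_n)>x)=O(n/x^2)$. Sum over $n$ and write $n=tx^2$. Dominated convergence yields, as $x\to\infty$,
\begin{equation}\label{tailu}
xu(x)\to\frac1{\sqrt{2\pi}}\int_0^\infty t^{-3/2}\,\P(M>t^{-1/2})\,dt
=\frac{2\E M}{\sqrt{2\pi}}=:c,
\end{equation}
and $0<c<\infty$.

Stop the walk when $L_o=x$. It has entered the subtree of a given child of the root a Poisson$(x)$ number of times. After $k$ entries, the local time at the child has the Gamma$(k)$ law. This subtree therefore fails to be covered with probability
\[
w(x)=e^{-x}+\sum_{k\ge1}e^{-x}\frac{x^k}{k!}\int_0^\infty\frac{y^{k-1}e^{-y}}{(k-1)!}\,u(y)\,dy.
\]
The subtrees behave independently and their number is Poisson$(1)$, so
\[
1-u=e^{-w}.
\]
Thus $g=w-u=-\log(1-u)-u$ is bounded, and $g(x)\sim c^2/(2x^2)$.

Write $\hat f(s)=\int_0^\infty e^{-sx}f(x)\,dx$ and $s_1=s/(1+s)$. Summing the series for $w$ gives the exact relation
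\[
\hat g(s)=\frac1{1+s}+\frac{\hat u(s_1)}{(1+s)^2}-\hat u(s).
\]
After differentiation,
\begin{equation}\label{laplace}
-\hat g'(s)=\frac1{(1+s)^2}+\frac{2\hat u(s_1)}{(1+s)^3}
+\Bigl(\hat u'(s)-\frac{\hat u'(s_1)}{(1+s)^4}\Bigr).
\end{equation}
Let $s\to0$. By \eqref{tailu},
\[
\hat u(s)\sim c\log(1/s),\qquad \hat u'(s)=O(s^{-1}),\qquad \hat u''(s)=O(s^{-2}).
\]
Since $s-s_1=O(s^2)$, the last bracket in \eqref{laplace} is bounded. So the right side of \eqref{laplace} is asymptotic to $2c\log(1/s)$. The left side is
\[
\int_0^\infty xe^{-sx}g(x)\,dx\sim\frac{c^2}2\log(1/s).
\]
Hence $c=4$, and \eqref{tailu} gives $\E M=2\sqrt{2\pi}$. The second moment bound in Proposition \ref{Mlimit} gives convergence of the means, which completes the proof.
\end{proof}

\section{Tail estimates}

The variable $M$ is close to half the square of the right endpoint $R$ of the support of the ISE, and this determines its tail.

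\begin{thm}
As $x\to\infty$ and $k\to\infty$,
\[
\log\P(M>x)\sim-\tfrac32\,x^{2/3},\qquad
(\E M^k)^{1/k}\sim(k/e)^{3/2}.
\]
\end{thm}

\begin{proof}
Take the Poisson offspring law. The discrete snake converges to the Brownian snake \cite{JM}, and filling in the edges changes $\max(-\eta)$ by $O(\sqrt{\log n})$ in probability. By symmetry, \eqref{sandwich} becomes in the limit
\[
R\ \le_{st}\ \sqrt{2M}\ \le_{st}\ R+\sqrt{2H},
\]
where $H$ is the height of the CRT.

The large deviation principle for the snake \cite{Serlet} gives, with lifetime twice the normalized excursion,
\[
\log\P(R>a)\sim-3\cdot2^{-5/3}a^{4/3}.
\]
Since $H$ has a Gaussian tail, $\P(\sqrt{2H}>\eps a)$ is negligible on this scale for every $\eps>0$. Putting $a=\sqrt{2x}$ proves the first claim.

For a positive variable $Z$, the relation $\log\P(Z>x)\sim-bx^p$ is equivalent to $(\E Z^k)^{1/k}\sim(k/(pbe))^{1/p}$; see \cite{Kasahara}, and \cite[Section 5]{JC} for this form. The second claim is the case $p=2/3$, $b=3/2$.
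\end{proof}

\section{Concluding remarks}

Part a) of Theorem \ref{basic} also compares covering with blanketing. On any finite tree, the value of $L_o$ needed for all local times to reach $\delta$, with the walk observed at the root, is stochastically at most $(\sqrt{M(T)}+\sqrt\delta)^2$.

Our treatment of cycles uses the fact that, during the relevant time, the walk sees only boundedly many sheets of the universal cover. It says nothing about spaces with cycles at all scales, such as the Sierpi\'nski gasket. Nor have we found a closed form for the mean of the limiting cover time without return, to which \eqref{wald} does not apply.

\end{document}
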